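\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\sK}{\mathscr K}
\newcommand{\sV}{\mathscr V}
\newcommand{\e}{\epsilon}
\newcommand{\dtv}{d_{\rm TV}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}
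\title[Mixing without Gibbs invariant distribution]{Mixing of metastable diffusion processes without Gibbs invariant distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the diffusion $dx=b(x)\,dt+\sqrt{2\e}\,dw$ when the drift has several attractors and the invariant distribution is not explicit. Assuming only confinement and the finiteness condition of Freidlin and Wentzell, we show that its law is exponentially close in total variation, uniformly in time, to the lift of a finite Markov chain, and that the two mixing times are asymptotically equal. We then prove an Eyring--Kramers formula for the jump rates whenever the optimal transitions lead from a hyperbolic equilibrium or limit cycle through a single hyperbolic saddle or saddle cycle. Neither a decomposition of the drift nor smoothness of the quasipotential is assumed. This gives sharp asymptotics of the mixing time beyond the Gibbs case treated by J.~Lee, and it proves the formula predicted by Bouchet and Reygner.
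\end{abstract}
\maketitle

\section{Introduction}

For probability measures $\mu,\nu$ on a common space, let $\dtv(\mu,\nu)=\sup_A|\mu(A)-\nu(A)|$. For a Markov process $X$, let $X(t;\mu)$ be its law at time $t$ when it starts from $\mu$, and put $X(t;x)=X(t;\delta_x)$. The mixing time is the first time at which $X(t;x)$ is within a prescribed distance of the invariant distribution for all admissible $x$. In a metastable system it is governed by rare transitions. Our purpose is to find its sharp asymptotics for diffusions whose invariant distribution is unknown.

\subsection{Metastable diffusion processes}
Consider the small random perturbation
\begin{equation}\label{sde}
dx_\e(t)=b(x_\e(t))\,dt+\sqrt{2\e}\,dw_t
\end{equation}
of the flow $\dot x=b(x)$ in $\R^d$. Its invariant distribution $\mu_\e$ is the Gibbs measure $Z_\e^{-1}e^{-U/\e}dx$ when
\begin{equation}\label{orth}
b=-(\nabla U+\ell),\qquad \nabla U\cdot\ell=0,
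\end{equation}
and, in addition, $\dv\ell=0$ \cite{LS}. These are strong restrictions. For a general drift, Freidlin and Wentzell \cite{FW} describe $\mu_\e$ and the transition times up to factors $e^{o(1/\e)}$, in terms of a quasipotential that may be merely Lipschitz.

\subsection{Slow mixing in the Gibbs case}
With a single, strongly attracting equilibrium, the process mixes in time of order $\log(1/\e)$ \cite{BJ}. The case of several equilibria was treated by Lee \cite{Lee}. He assumes \eqref{orth} with $\dv\ell=0$, that $U$ is Morse, and that the separatrices of its saddles end at local minima. Using the hierarchy of Markov chains of Landim, Lee and Seo \cite{LLS1,LLS2}, he obtains convergence in total variation on each time scale, the limiting distance to $\mu_\e$, and the asymptotics of the mixing time \cite[Theorems 2.5, 2.7, 2.11]{Lee}. He points out that the non-Gibbs case is open, because sharp transition rates are not available there.

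\subsection{Main contribution of this article}
We prove the following.
\begin{itemize}
\item For a confining $C^1$ drift with finitely many Freidlin--Wentzell classes, one finite Markov chain describes the law of $x_\e(t)$ in total variation. The error is exponentially small, uniformly over $t\ge e^{\eta/\e}$, for any $\eta>0$ (Theorem \ref{t:red}). The mixing times of the diffusion and of the chain are equivalent (Theorem \ref{t:mix}). No structure or nondegeneracy of the drift is required.
\item The jump rates obey an Eyring--Kramers formula for general smooth drifts, under a condition on the optimal transition routes alone (Theorem \ref{t:EK}). Attractors and saddles may be periodic orbits. This makes the mixing time explicit (Theorem \ref{t:exp}).
\item Under \eqref{orth}, with no condition on $\dv\ell$, the prefactor is the one derived formally by Bouchet and Reygner \cite{BR} (Theorem \ref{t:BR}).
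\end{itemize}

The reduction rests on an exact regeneration structure, together with the fact that the semigroups of all chains on $n$ states are analytic with a common constant. For the rates, the known obstacle is that neither the quasipotential nor the density is under control near the saddle. We therefore compute the flux at a fixed distance \emph{before} the saddle, where the quasipotential is automatically smooth along the optimal paths. Near the saddle we use sub- and supersolutions, so that only the positivity of the density matters there.

We do not compute the prefactor when an optimal route passes through several unstable classes, or through one that is degenerate or has higher index. Theorems \ref{t:red} and \ref{t:mix} still apply in these cases.

\subsection{Related works}
In the Gibbs case the Eyring--Kramers formula was proved in \cite{BEGK,LMS,LS}, and its spectral counterpart in \cite{LM,BLM}. The method of \cite{Lee} was carried over to the Curie--Weiss--Potts model in \cite{KL}. Without a Gibbs measure, Landim and Seo \cite{LSeo} treated diffusions on the circle. Le Peutrec, Michel and Nectoux \cite{LMN} obtained the mean exit time through a noncharacteristic boundary under \eqref{orth}, and left open the case of a saddle on the boundary. For transitions through a saddle or an unstable cycle we know only formal derivations of the prefactor \cite{BR,MS97,MS96,LRH}.

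The closest precursor of Theorem \ref{t:red} is due to Berglund \cite{Ber}. For randomly perturbed maps with linearly stable fixed points, he approximates the trace process on their neighborhoods by a finite chain, uniformly in time, with rates known up to logarithmic equivalence.

Several of our tools are borrowed. Regeneration by splitting is due to Nummelin \cite{Num}, and the use of forests to Freidlin and Wentzell \cite{FW}. The regularity of the quasipotential along minimizers goes back to Day and Darden \cite{DD}. The asymptotics of the density where the quasipotential is smooth go back to \cite{Sheu,Day,Mik}. The error-function ansatz with a phase solving an eikonal equation follows Bony, Le Peutrec and Michel \cite{BLM}. We prove the versions that we need.

\section{Model and results}

\subsection{Model}
Let $b\in C^1(\R^d;\R^d)$. Write $\cL=\e\Delta+b\cdot\nabla$ for the generator of \eqref{sde}, $P_t$ for its semigroup, and $\tau_A$ for the hitting time of $A$.

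\begin{assumption}\label{a:conf}
There are $\e_0>0$ and $\Psi\in C^2(\R^d)$, tending to $+\infty$ at infinity, such that $b\cdot\nabla\Psi+|\nabla\Psi|^2+\e_0(\Delta\Psi)^+\le-1$ outside a compact set.
\end{assumption}

For small $\e$ the process is then positive recurrent, and its law converges in total variation to the unique invariant distribution $\mu_\e$. We write $\mu_\e^A$ for $\mu_\e$ conditioned on $A$. The action and the quasipotential are
\[
I(\phi)=\frac14\int|\dot\phi-b(\phi)|^2dt,\qquad V(x,y)=\inf\{I(\phi):\phi\text{ joins $x$ to $y$ in finite time}\}.
\]
The function $V$ is locally Lipschitz and satisfies the triangle inequality. For sets, $V(A,B)$ is the infimum over $A\times B$. Call $x$ and $y$ equivalent if $V(x,y)=V(y,x)=0$. Each $\omega$-limit set of the flow lies in one equivalence class. Let $\sK$ be the family of those classes that contain an $\omega$-limit set. From now on, \emph{class} means a member of $\sK$. A class $L$ is \emph{stable} if $V(L,y)>0$ for all $y\notin L$.

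\begin{assumption}\label{a:fin}
The family $\sK$ is finite, and it has $n\ge2$ stable classes $\cM_1,\dots,\cM_n$.
\end{assumption}

Both assumptions are in force throughout. The finiteness is the standard condition of \cite[Chapter 6]{FW}. It holds, for instance, if the chain recurrent set consists of finitely many equilibria and periodic orbits. The hypotheses of \cite{Lee} imply both assumptions, with $\Psi=U/2$.

\subsection{Forest-structure}
Let $\sV=\{1,\dots,n\}$ and $V(i,j)=V(\cM_i,\cM_j)$, which is positive for $i\ne j$. A pair $(i,j)$, $i\neq j$, is \emph{direct} if $V(i,j)<V(i,k)+V(k,j)$ for all $k\ne i,j$.

A \emph{forest} $F$ is a set of directed edges on $\sV$, without cycles, such that at most one edge leaves each vertex. The vertices left by no edge are its \emph{roots}, and $k(F)$ is their number. A \emph{tree} is a forest with one root. We write $i\rightsquigarrow j$ if the path of $F$ that starts at $i$ ends at the root $j$. For a function $r$ on edges, put $r(F)=\prod_{e\in F}r(e)$.

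\begin{definition}
The \emph{cost} of $F$ is $V(F)=\sum_{(i,j)\in F}V(i,j)$. Let $V_k$ be the least cost of a forest with $k$ roots. A forest is \emph{optimal} if $V(F)=V_{k(F)}$. A pair is \emph{essential} if it is an edge of an optimal forest.
\end{definition}

\subsection{Main result on metastability}
Put $v_i=V(\cM_i,\cdot)$ and $\cE_i^s=\{v_i\le s\}$. The \emph{valleys} are $\cE_i=\cE_i^{r_0}$. Here $r_0>0$ is fixed so small that $\cE_i$ meets no class other than $\cM_i$, and
\begin{equation}\label{r0}
2r_0<V(i,j)\ \ (i\ne j),\qquad 2r_0<V(i,k)+V(k,j)-V(i,j)\ \ \big((i,j)\text{ direct},\ k\ne i,j\big).
\end{equation}
Fix $z_i\in\cM_i$, and let $\tau_i$ be the hitting time of $\bigcup_{k\ne i}\cE_k$. Let $y_\e$ be the Markov chain on $\sV$ with jump rates
\begin{equation}\label{rates}
r_\e(i,j)=\frac{\PP_{z_i}[x_\e(\tau_i)\in\cE_j]}{\EE_{z_i}[\tau_i]}.
\end{equation}
Denote its generator by $Q_\e$. For small $\e$ it has a unique invariant distribution $\nu_\e$. Finally, let $\mathfrak a^\e_x(i)$ be the probability that $\cE_i$ is the first valley visited from $x$.

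\begin{theorem}\label{t:red}
Let $\cK$ be compact and $\eta>0$. There is $c>0$ such that, for all small $\e$, all $x\in\cK$ and all $t\ge e^{\eta/\e}$,
\begin{equation}\label{red}
\dtv\Big(x_\e(t;x),\ \sum_{j\in\sV}y_\e(t;\mathfrak a_x^\e)(j)\,\mu_\e^{\cE_j}\Big)\le e^{-c/\e}.
\end{equation}
If the orbit of $x$ converges to a stable class that is a hyperbolic equilibrium, and if $\varrho_\e/\log(1/\e)\to\infty$, then the left-hand side tends to zero uniformly over $t\ge\varrho_\e$.
\end{theorem}

By the Markov property, \eqref{red} extends to the joint law at finitely many times whose gaps are at least $e^{\eta/\e}$.

\subsection{Main result on mixing}
Fix a compact set $\cK$ that contains the stable classes, and define
\begin{align*}
T^{\rm mix}_\e(\delta)&=\inf\{t\ge0:\sup_{x\in\cK}\dtv(x_\e(t;x),\mu_\e)\le\delta\},\\
\mathfrak T_\e(\delta)&=\inf\{t\ge0:\max_{i\in\sV}\dtv(y_\e(t;i),\nu_\e)\le\delta\}.
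\end{align*}

\begin{theorem}\label{t:mix}
For each $\eta>0$ there is $c>0$ such that, for all small $\e$, $x\in\cK$ and $t\ge e^{\eta/\e}$,
\begin{equation}\label{prof}
\big|\dtv(x_\e(t;x),\mu_\e)-\dtv(y_\e(t;\mathfrak a^\e_x),\nu_\e)\big|\le e^{-c/\e}.
\end{equation}
Moreover, $T_\e^{\rm mix}(\delta)/\mathfrak T_\e(\delta)\to1$ for every $\delta\in(0,1/2)$.
\end{theorem}

\subsection{Eyring--Kramers formula}
In the remaining results $b$ is $C^\infty$. An \emph{optimal route} from a class $L_0$ to another class $L_k$ is a sequence of classes $L_0,\dots,L_k$, consecutive ones being distinct, with $\sum_lV(L_{l-1},L_l)=V(L_0,L_k)$. Its members are then all distinct. A \emph{connection} from $L$ to $L'\neq L$ is a bounded curve $\gamma:\R\to\R^d$, taken up to time shifts, that approaches $L$ at $-\infty$ and $L'$ at $+\infty$ and has action $V(L,L')$.

\begin{definition}
A \emph{gate} is a class that is either a hyperbolic equilibrium with exactly one unstable eigenvalue, or a hyperbolic periodic orbit with exactly one Floquet multiplier outside the unit disc, this multiplier being positive. The pair $(i,j)$ is \emph{regular} if
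\begin{enumerate}
\item $\cM_i$ is a hyperbolic equilibrium or a hyperbolic periodic orbit;
\item every optimal route from $\cM_i$ to $\cM_j$ has at most one intermediate class, and such a class is a gate.
\end{enumerate}
These intermediate classes are the \emph{gates of the pair}. The connections from $\cM_i$ to them are its \emph{instantons}. We put $\iota_i=\dim\cM_i\in\{0,1\}$.
\end{definition}

Gates are unstable, so regular pairs are direct. The next proposition provides the ingredients of the prefactor.

\begin{proposition}\label{p:geo}
Let $(i,j)$ be regular and $v=v_i$.
\begin{enumerate}
\item The function $v$ is smooth on an open set $\Omega$ that contains $\cM_i$ and all instantons, and in which all orbits of $-(b+2\nabla v)$ converge to $\cM_i$. There is a unique smooth $A>0$ on $\Omega$ with
\begin{equation}\label{transp}
(b+2\nabla v)\cdot\nabla A+(\dv b+\Delta v)A=0,\qquad\int_{\cM_i}A\,(\det\nabla^2_\perp v)^{-1/2}=1 .
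\end{equation}
Here $\nabla^2_\perp v$ is the Hessian normal to $\cM_i$, and the integral is with respect to arc length, or is the value at $\cM_i$ if $\iota_i=0$.
\item The pair has at least one gate. Near each of its gates $\Gamma$ there is a smooth function $\zeta$, with $\nabla\zeta\ne0$, that vanishes on the local stable manifold of $\Gamma$, is positive on the side attracted to $\cM_j$, and solves
\begin{equation}\label{eik}
b\cdot\nabla\zeta=\zeta|\nabla\zeta|^2.
\end{equation}
The flow $\psi_t$ of $b-2\zeta\nabla\zeta$ contracts a neighborhood $\cN_\Gamma$ onto $\Gamma$. We put
\[
A_\Gamma(x)=\exp\Big\{-\int_0^\infty(\zeta\Delta\zeta)(\psi_tx)\,dt\Big\}.
\]
\item For small $\rho>0$, each instanton to $\Gamma$ meets $\Sigma_\Gamma=\cN_\Gamma\cap\{\zeta=-\rho\}$ exactly once. The crossing points form a nonempty compact set. They are the minimizers of $v$ on $\Sigma_\Gamma$, and the minimum is $V(i,j)-\rho^2/2$.
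\end{enumerate}
\end{proposition}

An instanton $\gamma$ is \emph{nondegenerate} if its crossing point $y$ is a nondegenerate minimum of $v|_{\Sigma_\Gamma}$. In that case let
\begin{equation}\label{omega}
\omega(\gamma)=\frac{A(y)\,A_\Gamma(y)\,|\nabla\zeta(y)|}{2\pi\sqrt{\det\nabla^2(v|_{\Sigma_\Gamma})(y)}}.
\end{equation}
Neither nondegeneracy nor $\omega(\gamma)$ depends on $\rho$ (Lemma \ref{l:indep}).

\begin{theorem}\label{t:EK}
Let $(i,j)$ be regular and let $\rho$ be small. For each gate $\Gamma$ of the pair, let $\Sigma'_\Gamma$ be a compact neighborhood, in $\Sigma_\Gamma\cap\Omega$, of the crossing points. Then
\begin{equation}\label{EKint}
r_\e(i,j)=\frac{1+o(1)}{2\pi}\,(2\pi\e)^{(\iota_i+1-d)/2}\sum_\Gamma\int_{\Sigma'_\Gamma}A\,A_\Gamma\,|\nabla\zeta|\,e^{-(v+\rho^2/2)/\e}\,dS.
\end{equation}
If all instantons are nondegenerate, then there are finitely many, and
\begin{equation}\label{EK}
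r_\e(i,j)=(1+o(1))\,\omega(i,j)\,(2\pi\e)^{\iota_i/2}\,e^{-V(i,j)/\e},\qquad\omega(i,j):=\sum_\gamma\omega(\gamma).
\end{equation}
\end{theorem}

\begin{remark}
When the gate is a periodic orbit, \eqref{EK} contains no factor that is periodic in $\log\e$. Such a modulation does occur in the exit location \cite{BG}, and the formal analysis of \cite{MS96} had predicted one for the rate as well.
\end{remark}

Suppose now that every essential pair is regular and has only nondegenerate instantons. Let $\bar r_\e(i,j)$ be the right-hand side of \eqref{EK}, without the $o(1)$, for essential pairs, and zero for the others. Put
\[
\theta_\e=\frac{\sum_{k(F)=2}\bar r_\e(F)}{\sum_{k(F)=1}\bar r_\e(F)},\qquad
\varpi(F)=\lim_{\e\to0}\frac{\theta_\e^{1-k(F)}\,\bar r_\e(F)}{\sum_{k(F')=1}\bar r_\e(F')} .
\]
Thus $\theta_\e=(1+o(1))\,C\e^{l/2}e^{(V_1-V_2)/\e}$ for an explicit $C>0$ and an integer $l$. If all stable classes are equilibria, then $l=0$.

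\begin{theorem}\label{t:exp}
Under these hypotheses the following hold.
\begin{enumerate}
\item The bounds \eqref{red} and \eqref{prof} hold for the chain with rates $\bar r_\e$, with $o(1)$ in place of $e^{-c/\e}$.
\item The limits $\varpi(F)$ exist and are finite. There is a continuous semigroup of stochastic matrices $(p_t)_{t>0}$ with
\begin{equation}\label{lap}
\int_0^\infty ze^{-zt}p_t(i,j)\,dt=\frac{\sum_{F:\,i\rightsquigarrow j}z^{k(F)}\varpi(F)}{\sum_Fz^{k(F)}\varpi(F)},\qquad z>0.
\end{equation}
\item Let $\nu(j)$ be the sum of $\varpi$ over the trees rooted at $j$. For every $\delta\in(0,1)$,
\[
\lim_{\e\to0}\frac{T^{\rm mix}_\e(\delta)}{\theta_\e}=\mathfrak T(\delta):=\inf\{t>0:\max_i\dtv(p_t(i,\cdot),\nu)\le\delta\}.
\]
The limit is finite, and it is positive if $\delta<1/2$.
\end{enumerate}
\end{theorem}

If $\varpi$ is carried by one tree and one forest with two roots, both have weight one. Then \eqref{lap} gives $\max_i\dtv(p_t(i,\cdot),\nu)=e^{-t}$, so that $T_\e^{\rm mix}(\delta)\sim\theta_\e\log(1/\delta)$.

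\subsection{Orthogonal decomposition and the double-well case}
Let $b$ be as in \eqref{orth}, with $U$ and $\ell$ smooth, $U$ Morse and $U\to\infty$ at infinity. Put $b^\dagger=-(\nabla U-\ell)$. A \emph{saddle} is a critical point $\sigma$ of index one, and $\lambda_\sigma$ is the positive eigenvalue of $Db(\sigma)$. Let $\Theta(x,y)$ be the infimum of $\max U$ over the paths from $x$ to $y$.

\begin{theorem}\label{t:BR}
Suppose that the unstable separatrices of every saddle, for $b$ and for $b^\dagger$, end at local minima of $U$. The stable classes are the local minima $m_1,\dots,m_n$. Let $(i,j)$ be essential, or arbitrary if $n=2$. Then $(i,j)$ is regular, its instantons are nondegenerate, $V(i,j)=\Theta(m_i,m_j)-U(m_i)$, and
\begin{equation}\label{BR}
\omega(i,j)=\sum_\sigma\frac{\lambda_\sigma}{2\pi}\sqrt{\frac{\det\nabla^2U(m_i)}{-\det\nabla^2U(\sigma)}}\ \exp\Big\{\int_{-\infty}^\infty(\dv\ell)(\gamma_\sigma(t))\,dt\Big\}.
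\end{equation}
The sum is over the saddles of height $\Theta(m_i,m_j)$ that have a $b$-separatrix ending at $m_j$ and a $b^\dagger$-separatrix $\gamma_\sigma$ ending at $m_i$. In particular, Theorem \ref{t:exp} applies.
\end{theorem}

Suppose that the only critical points are two minima and one saddle. The hypothesis on separatrices is then automatic, and $\EE_{m_1}[\tau_{\cE_2}]=1/r_\e(1,2)$. So \eqref{EK} and \eqref{BR} give the formula of \cite{BR}. If moreover $U(m_1)>U(m_2)$, then $T^{\rm mix}_\e(\delta)\sim\EE_{m_1}[\tau_{\cE_2}]\log(1/\delta)$.

\begin{remark}
For $\dv\ell=0$ the exponential factor in \eqref{BR} equals one. In that case \cite{Lee} obtains the constants with less smoothness and with the hypothesis on separatrices for $b$ only. We need it also for $b^\dagger$, because the prefactor depends on the path by which the saddle is reached. Theorems \ref{t:red} and \ref{t:mix} need neither hypothesis.
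\end{remark}

\subsection*{Organization of the article}
Sections \ref{s:ld} and \ref{s:fin} contain estimates for the diffusion and for finite chains. Theorem \ref{t:red} is proved in Section \ref{s:red}. Section \ref{s:mix} proves Theorem \ref{t:mix}, and derives Theorem \ref{t:exp} from Theorem \ref{t:EK}. Proposition \ref{p:geo}, Theorem \ref{t:EK} and Theorem \ref{t:BR} are proved in Sections \ref{s:geo}, \ref{s:EK} and \ref{s:BR}. Inequalities involving $\e$ are asserted for all sufficiently small $\e$.

\section{Large deviation estimates}\label{s:ld}

\subsection{Confinement and valleys}
Let $\cK$ be compact. By Assumption \ref{a:conf}, there is $C_0\ge\max_\cK\Psi$ such that $\cL e^{\Psi/\e}\le-e^{\Psi/\e}+e^{C_0/\e}$. Hence
\begin{equation}\label{lyap}
P_t\mathcal W\le e^{-t}\mathcal W+e^{-1/\e},\qquad\text{where }\mathcal W=e^{(\Psi-C_0-1)/\e}.
\end{equation}
By Dynkin's formula, for each $M$ there is a compact set that the process, started in $\cK$, leaves before time $t$ with probability at most $(1+t)e^{-M/\e}$. Outside a compact set we also have
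\[
\tfrac14|\dot\phi-b|^2\ge\nabla\Psi\cdot(\dot\phi-b)-|\nabla\Psi|^2\ge\nabla\Psi\cdot\dot\phi .
\]
So paths of bounded action that start in $\cK$ stay in a compact set. In particular, the classes and the sets $\cE_i^s$ are compact.

\begin{lemma}\label{l:val}
For every $x$ there is $i$ with $V(x,\cM_i)=0$. The valleys are disjoint and forward invariant, and $V(\cdot,\cM_i)=0$ on $\cE_i$. For $i\neq j$ we have $V(\cM_i,\cE_j)=V(i,j)$ and $V(\cE_i,\cE_j)\ge V(i,j)-r_0>r_0$.
\end{lemma}

\begin{proof}
Every point reaches the class of its $\omega$-limit set at no cost. If a class $L$ is unstable, then $V(L,y)=0$ for some $y\notin L$, so $V(L,L')=0$ for a class $L'\ne L$. The relation $V(L,L')=0$ is a partial order on the finite set $\sK$, and the first claim follows. If $x\in\cE_i$ and $V(x,\cM_k)=0$, then $V(i,k)\le r_0$, so $k=i$. The other claims follow from the triangle inequality.
\end{proof}

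\subsection{Standard facts}
The following hold uniformly for points in a compact set.

\smallskip
(F1) \emph{Large deviations} \cite[Chapters 4 and 5]{FW}. Fix $t_0,M,\rho>0$. The process stays within $\rho$ of a given path $\phi$ on $[0,t_0]$ with $I(\phi)\le M$ with probability at least $e^{-(I(\phi)+\rho)/\e}$. For $s\le M$, it is at distance at least $\rho$ from all paths of action at most $s$ with probability at most $e^{-(s-\rho)/\e}$. In particular, $\PP_y[\tau_B\le t_0]\le e^{-(V(y,B)\wedge M-\rho)/\e}$ for all closed $B$.

\smallskip
(F2) \emph{Harnack inequality and local boundedness} \cite{Lie}. After rescaling space and time by $\e$, the Kolmogorov equations become heat equations with locally bounded drift. Applying the parabolic Harnack inequality $\lceil\rho/\e\rceil$ times gives
\[
P_{1+\rho}(y,\cdot)\ge e^{-C\rho/\e}P_1(z,\cdot)\qquad\text{if }|y-z|\le\rho,\ \ \e\le\rho\le1 .
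\]
For $t\geq1$ the density of $P_t(z,\cdot)$ is at most $C\e^{-d}$ on compact sets. If $g\ge0$ and $\cL^*g=f$, then $g(y)\le C\e^{-d}\int_{B(y,\e)}g+C\e\sup_{B(y,\e)}|f|$.

\smallskip
(F3) \emph{Nearby starting points.} For a Lipschitz drift, apply Girsanov's theorem to the shift $(1-t)(y-x)$. It shows that the laws at time one from $x$ and from $y$ have relative entropy at most $C|x-y|^2/\e$. Their distance in total variation is therefore at most $C|x-y|/\sqrt\e$, and also at most $1-\frac12e^{-C|x-y|^2/\e}$.

\smallskip
(F4) \emph{Tracking.} Let $\cC$ be a compact subset of the basin of an attracting hyperbolic equilibrium or periodic orbit. Let $B$ be a neighborhood of the attractor, and $\cC'$ a neighborhood of the closure of the forward orbit of $\cC$. There are $t_1,c_1>0$ such that, with probability at least $1-e^{-c_1/\e}$, the process started in $\cC$ stays in $\cC'$ during $[0,1/\e]$ and in $B$ during $[t_1,1/\e]$. This follows from Gronwall's lemma on successive intervals of bounded length. It remains true if the drift is perturbed by $O(\e)$.

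\subsection{An upper bound for long times}
Let $N=|\sK|$.

\begin{lemma}\label{l:ld}
Fix a compact set $\cK$ and $M,\rho>0$. For all $x\in\cK$, all closed $B$ and all $t\ge1$,
\[
\PP_x[\tau_B\le t]\le t^N e^{-(V(x,B)\wedge M-\rho)/\e}.
\]
\end{lemma}

\begin{proof}
Up to an error $2te^{-M/\e}$, the process stays in a compact set $\cK'$ until time $t$. Let $G_L$, $L\in\sK$, be disjoint open $\rho'$-neighborhoods of the classes, and let $G$ be their union. Every orbit eventually stays in $G$. By compactness there is an integer $t_1$ such that each orbit from $\cK'$ is in $G$ at one of the times $1,\dots,t_1$. By lower semicontinuity, paths in $\cK'$ that are outside $G$ at all these times have action bounded away from zero. Hence there is an integer $t_0$ such that paths in $\cK'$ that are outside $G$ at the times $1,\dots,t_0$ have action larger than $M+1$. By (F1), up to another error $2te^{-M/\e}$, the process is never outside $G$ at $t_0$ consecutive positive integer times before $t$.

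Suppose that $\tau_B\le t$ and that neither exceptional event occurs. Put $s_0'=0$. Let $s_{l}$ be the first integer time in $(s'_{l-1},\tau_B]$ at which the process is in $G$, say in $G_{L_l}$. Let $s_l'$ be the last integer time up to $\tau_B$ at which it is in $G_{L_l}$. The classes $L_l$ are distinct, so the construction stops after $k\le N$ steps. Also $s_l-s'_{l-1}\le t_0$ and $\tau_B-s_k'\le t_0$.

There are at most $Ct^N$ choices for the data $(L_l,s_l,s'_l)_{l\leq k}$. For each choice, apply the Markov property at the times $s_l'$ and then (F1). By the triangle inequality, the probability is at most $e^{-(V(x,B)\wedge M-CN\rho')/\e}$. Take $\rho'$ small.
\end{proof}

\section{Finite Markov chains}\label{s:fin}

Let $Q$ be a generator on $\sV$ with rates $r$. We use the supremum norm and the corresponding operator norm. The matrix-forest theorem \cite{CA} states that
\begin{equation}\label{forest}
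\det(z-Q)=\sum_Fz^{k(F)}r(F),\qquad z(z-Q)^{-1}(i,j)=\frac{\sum_{F:\,i\rightsquigarrow j}z^{k(F)}r(F)}{\det(z-Q)} .
\end{equation}
By a theorem of Dmitriev and Dynkin \cite{DmD}, every nonzero eigenvalue $\lambda$ of $-Q$ satisfies
\begin{equation}\label{sector}
|\arg\lambda|\le\pi/2-\pi/n .
\end{equation}

\begin{lemma}\label{l:ana}
There is $C$, depending only on $n$, such that $\|Qe^{tQ}\|\le C/t$ for all $t>0$. Moreover, let $Q'$ be a generator with rates $r'$ such that, for every $k$,
\[
\sum_{k(F)=k}|r(F)-r'(F)|\le\beta\sum_{k(F)=k}r(F).
\]
Then $\sup_{t\ge0}\|e^{tQ}-e^{tQ'}\|\le C\beta$.
\end{lemma}

\begin{proof}
Let $\mathbb S=\{z\neq0:|\arg z|\le\pi/2+\pi/(2n)\}$. By \eqref{sector}, $|z+\lambda|\ge c(|z|+|\lambda|)$ for $z\in\mathbb S$ and every eigenvalue $\lambda$ of $-Q$. Hence $|\det(z-Q)|\ge c^n\det(|z|-Q)$. The polynomials in \eqref{forest} have nonnegative coefficients, so
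\begin{equation}\label{res}
\|z(z-Q)^{-1}\|\le C\qquad(z\in\mathbb S).
\end{equation}
Passing from $Q$ to $Q'$ changes the numerator and the denominator in \eqref{forest} by at most $\beta\det(|z|-Q)$. Using \eqref{res} for $Q'$, we get $\|(z-Q)^{-1}-(z-Q')^{-1}\|\le C\beta/|z|$ on $\mathbb S$. Both claims now follow from $e^{tQ}=\frac1{2\pi\mathrm i}\int e^{tz}(z-Q)^{-1}dz$, where the contour is the boundary of $\mathbb S\cap\{|z|\ge1/t\}$.
\end{proof}

It follows that $\|Q^ke^{tQ}\|\le(Ck/t)^k$. So every sequence of semigroups on $\sV$ has a subsequence that converges, locally uniformly on $(0,\infty)$, to a real analytic semigroup $(p_t)_{t>0}$ of stochastic matrices. Suppose that invariant distributions converge to $\nu$ along it, and put $d(t)=\max_i\dtv(p_t(i,\cdot),\nu)$. Then $d$ is continuous and nonincreasing, and $d(kt)\le(2d(t))^k$ for integers $k\geq1$.

\begin{lemma}\label{l:strict}
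If $d(t)\to0$ as $t\to\infty$, then $d$ takes each positive value at most once.
\end{lemma}

\begin{proof}
Otherwise $d=\delta>0$ on an interval. One of the finitely many analytic functions $p_t(i,B)-\nu(B)$ then equals $\delta$ on a set with an accumulation point, and so for all $t$. This contradicts $d(t)\to0$.
\end{proof}

\begin{lemma}\label{l:direct}
If $F$ has the least cost among the forests with the same roots, then its edges are direct. In particular, essential pairs are direct.
\end{lemma}

\begin{proof}
Suppose that $(i,j)\in F$ and $V(i,j)=V(i,k)+V(k,j)$ with $k\neq i,j$. Replace $(i,j)$ by $(i,k)$. If the path of $F$ from $k$ passes through $i$, also replace the edge leaving $k$ by $(k,j)$. In both cases we obtain a cheaper forest with the same roots.
\end{proof}

\section{Proof of Theorem \ref{t:red}}\label{s:red}

We may assume that $\eta$ is small, in particular that $\eta<r_0/20$, and that $\cK$ contains the valleys. Put
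\[
T=e^{\eta/(2N\e)},\qquad P=P_T .
\]
The letter $\kappa$ stands for a quantity $e^{-c/\e}$, where $c>0$ may depend on $\eta$ and $\cK$ and may change from line to line. By Lemma \ref{l:ld}, for fixed $k$ and $M$, and for $x$ in a compact set,
\begin{equation}\label{ld}
\PP_x[\tau_B\le kT]\le e^{-(V(x,B)\wedge M-\eta)/\e}.
\end{equation}

\subsection{Regeneration}

\begin{lemma}\label{l:reg}
There are probability measures $\pi_i$, supported in $\cE_i^{3\eta}$, and functions $a_i\ge0$, such that $R(x,\cdot):=P(x,\cdot)-\sum_ia_i(x)\pi_i$ is a nonnegative kernel and the following hold.
\begin{enumerate}
\item $a_i=\mathfrak a^\e_\cdot(i)+O(\kappa)$ on $\cK$, and $R(1+\mathcal W)\le\kappa(1+\mathcal W)$ on $\R^d$.
\item $\dtv(\pi_i,\mu_\e^{\cE_i})\le\kappa$, and $\dtv(\pi_iP_s,\pi_i)\le\kappa$ for $s\le T$.
\item $a_j\ge e^{-(V(i,j)+\eta)/\e}$ on $\cE_i$ for $j\ne i$.
\item $\pi_i$ has a density bounded by $C\e^{-d}$, which is smooth if $b$ is.
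\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: a Doeblin bound.} Fix a small $\rho>0$. By Lemma \ref{l:val} and compactness, there is $t_1$ such that each point of $\cE_i$ is joined to $z_i$ by a path of duration at most $t_1$ and action at most $\rho$. Given $y\in\cE_i$ and a large $t_2$, follow the flow from $y$ for a time $t_2-t_1$, and then take such a path. Slow the resulting path down linearly so that its duration is exactly $t_2$. Its action is at most $2\rho+Ct_1^2/t_2\le3\rho$. By (F1) and (F2), with $t_0=t_2+1+\rho$ and $\rho$ small enough,
\[
P_{t_0}(y,\cdot)\ge\alpha P_1(z_i,\cdot)\quad(y\in\cE_i),\qquad\alpha:=T^{-1/2}.
\]

\emph{Step 2: iteration.} Start from $y\in\cE_i^{3\eta}$. By \eqref{ld}, the process leaves $\cE_i$ before time $T$ with probability at most $\beta=e^{-\eta/\e}$. At each step of length $t_0$, toss an independent coin with success probability $\alpha$. If the coin succeeds and the process is in $\cE_i$, let it move according to $P_1(z_i,\cdot)$. Decomposing over the first success gives
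\[
P_{T/2}(y,\cdot)\ge\sum_{1\leq k\le T/(2t_0)}\alpha\big((1-\alpha)^{k-1}-\beta\big)^+\,P_{1+T/2-kt_0}(z_i,\cdot).
\]
The measure on the right does not depend on $y$, and by \eqref{ld} it gives mass at least $1-\kappa$ to $\cE_i^{2\eta}$. Multiply it by a smooth cutoff that equals one on $\cE_i^{2\eta}$ and is supported in $\cE_i^{3\eta}$. Let $\pi_i$ be the normalized result. Then (4) holds by (F2), and $P_{T/2}(y,\cdot)\ge(1-\kappa)\pi_i$ on $\cE_i^{3\eta}$. With this $\kappa$, put
\[
a_i(x)=(1-\kappa)P_{T/2}(x,\cE_i^{3\eta}).
\]
Then $R\ge0$.

\emph{Step 3: the estimates.} By Lemma \ref{l:val} and (F1), from any point of a compact set the process enters $\bigcup_l\cE_l^\eta$ within a bounded time with probability at least $T^{-1/2}$. By iteration and confinement, from $x\in\{\Psi\le C_0+2\}$ it does so before time $T/2$ with probability $1-O(\kappa)$. By \eqref{ld}, up to an error $\kappa$, it then stays in the corresponding set $\cE_l^{3\eta}$ until time $T$, and it visits only one valley before $T$. Hence $a_i=\mathfrak a^\e_\cdot(i)+O(\kappa)$ and $R1\le\kappa$ on $\{\Psi\le C_0+2\}$. Outside this set, $R1\le1\le e^{-1/\e}\mathcal W$. Together with \eqref{lyap}, this proves (1).

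In particular, $P(x,\cdot)\ge(1-\kappa)\pi_i$ on $\cE_i$. So $\mu_\e=\mu_\e P\ge(1-\kappa)\mu_\e(\cE_i)\pi_i$, that is, $\mu_\e^{\cE_i}\ge(1-\kappa)\pi_i$. Next, $\pi_iP_s$ is within $\kappa$ of $P_{T+s}(z_i,\cdot)=P_s(z_i,\cdot)P$. The latter is within $\kappa$ of $\pi_i$, since $P_s(z_i,\cE_i)\ge1-\kappa$. This proves (2).

Finally, $V(\cdot,\cM_j)\le V(i,j)$ on $\cE_i$. By (F1), the process started in $\cE_i$ enters $\cE_j^\eta$ within a bounded time with probability at least $e^{-(V(i,j)+\eta/2)/\e}$. Then \eqref{ld} gives (3).
\end{proof}

Attach to each interval $[(k-1)T,kT]$ a mark in $\{0\}\cup\sV$. Given the path, the marks are independent. An interval with endpoint values $x,y$ receives the mark $l\in\sV$ with probability $a_l(x)\pi_l(dy)/P(x,dy)$. Let $S$ be the end of the first interval with a nonzero mark, and let $J$ be that mark. Put
\[
h_l=\sum_{k\ge0}R^ka_l,\qquad q(i,l)=\pi_i(h_l),\qquad Q=q-\mathrm{Id}.
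\]
Then $\PP_x[J=l,\ x_\e(S)\in\cdot\,]=h_l(x)\pi_l$, and the strong Markov property holds at $S$. By Lemma \ref{l:reg}(1), $\PP_x[S>kT]=R^k1(x)\le2\kappa^k$ for $x\in\cK$. The matrix $q$ is stochastic, and $\|Q\|\le\kappa$.

Combine the tail bound on $S$ with \eqref{ld}. For $x\in\cE_i^{3\eta}$ and closed subsets $B,B'$ of a fixed compact set, we obtain
\begin{align}
\EE_x[S/T;\ \tau_B\le S]&\le e^{-(V(\cM_i,B)-5\eta)/\e},\label{one}\\
\PP_x[\text{visit $B$ and then $B'$ by time $S$}]&\le e^{-(V(\cM_i,B)+V(B,B')-6\eta)/\e}.\label{two}
\end{align}
With Lemma \ref{l:reg}(3), this gives
\begin{equation}\label{qb}
e^{-(V(i,j)+\eta)/\e}\le q(i,j)\le e^{-(V(i,j)-5\eta)/\e}\qquad(i\ne j).
\end{equation}

\subsection{Approximation by the embedded chain}

\begin{lemma}\label{l:duh}
For $x\in\cK$, $t\ge T$ and measurable $\varphi$ with $|\varphi|\le1$,
\[
P_t\varphi(x)=\sum_{i,j}\mathfrak a_x^\e(i)\,e^{tQ/T}(i,j)\,\mu_\e^{\cE_j}(\varphi)+O(\kappa).
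\]
\end{lemma}

\begin{proof}
Regard $a=(a_l)$ and $h=(h_l)$ as row vectors. Since $Rh=h-a$, we have $Ph=h+aQ$. Also $h-a\ge0$, and its entries sum to $R1$. Let $\|f\|\le1$ and $u_s=e^{sQ}f$. Since $\|u_{s+1}-u_s-Qu_s\|\le\|Q\|\,\|Qu_s\|$,
\[
|P(hu_s)-hu_{s+1}|\le(R1+\|Q\|)\|Qu_s\|\le\kappa(1+\mathcal W)\|Qu_s\|.
\]
By \eqref{lyap}, $P^k(1+\mathcal W)\le2$ on $\cK$ for all $k$. A telescoping sum therefore gives
\[
|P^m(hf)(x)-h(x)u_m|\le2\kappa\sum_{s\ge0}\|Qu_s\|.
\]
Lemma \ref{l:ana} gives $\|Qu_s\|\le C/(1+s)$. By \eqref{qb}, all jump rates of $Q$ are at least $e^{-C/\e}$, so also $\|Qu_s\|\le C\exp(-se^{-C/\e})$. The sum is thus $O(1/\e)$, and the right-hand side is $O(\kappa)$ uniformly in $m$.

Write $t=(m+1)T+s$ with $0\le s<T$, and take $f_l=\pi_l(P_s\varphi)$. Then
\[
P_t\varphi(x)=P^m(af+RP_s\varphi)(x)=P^m(hf)(x)+O(\kappa).
\]
It remains to use Lemma \ref{l:reg}(1)--(2) and $\|e^{mQ}-e^{tQ/T}\|\le2\|Q\|$.
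\end{proof}

\subsection{Identification of the rates}

\begin{lemma}\label{l:rates}
For all $i\ne j$ we have $r_\e(i,j)\le e^{-(V(i,j)-6\eta)/\e}$. If $(i,j)$ is direct, then $r_\e(i,j)=(1+O(\kappa))\,q(i,j)/T$.
\end{lemma}

\begin{proof}
Write $\tau=\tau_i$ and $\lambda=1-q(i,i)$. Let $\|\cdot\|$ be the supremum over $\cE_i^{3\eta}$. Consider the two pairs of functions
\[
(f,\varphi)=\big(\EE_\cdot[\tau],\ \EE_\cdot[\tau\wedge S]\big),\qquad(f,\varphi)=\big(\PP_\cdot[x_\e(\tau)\in\cE_j],\ \PP_\cdot[\tau\le S,\,x_\e(\tau)\in\cE_j]\big).
\]
In both cases $\|f\|<\infty$ and $f(x)=\varphi(x)+\EE_x[f(x_\e(S));S<\tau]$. We have $\{S<\tau\}=\{J=i\}\setminus\{J=i,\tau\le S\}$. By \eqref{two}, \eqref{qb} and Lemma \ref{l:val}, the subtracted event has probability at most $\kappa\lambda$. Hence
\[
f=\varphi+h_i\,\pi_i(f)-E\quad\text{on }\cE_i^{3\eta},\qquad0\le E\le\kappa\lambda\|f\|.
\]
Integration against $\pi_i$ gives $\lambda\pi_i(f)=\pi_i(\varphi)-\pi_i(E)$. It follows that $\|f\|\le\|\varphi\|+\pi_i(\varphi)/\lambda$, and then
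\[
f(z_i)=(1+O(\kappa))\,\pi_i(\varphi)/\lambda+O(\|\varphi\|).
\]
For the first pair, $\varphi=(1+O(\kappa))T$, so $\EE_{z_i}[\tau]=(1+O(\kappa))T/\lambda$. The second pair therefore gives
\[
Tr_\e(i,j)=(1+O(\kappa))\pi_i(\varphi)+O(\lambda\|\varphi\|),\qquad\|\varphi\|\le e^{-(V(i,j)-5\eta)/\e}.
\]
This proves the upper bound. Moreover, $\lambda\|\varphi\|\le\kappa q(i,j)$ by \eqref{qb} and \eqref{r0}.

If exactly one of the events $\{J=j\}$ and $\{\tau\le S,x_\e(\tau)\in\cE_j\}$ occurs, then by time $S$ the process visits either $\cE_j$ and then another valley, or some $\cE_l$ with $l\ne i,j$ and then $\cE_j$. For a direct pair, \eqref{two} and \eqref{r0} bound the probability of this by $Ce^{-(V(i,j)+r_0-6\eta)/\e}\le\kappa q(i,j)$. So $\pi_i(\varphi)=(1+O(\kappa))q(i,j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:red}]
By Lemmas \ref{l:direct} and \ref{l:rates}, the weights of an optimal forest for $Q_\e$ and for $Q/T$ agree up to a factor $1+O(\kappa)$. They are at least $e^{-(V_k+3n\eta)/\e}$, where $k$ is the number of roots. In particular some tree has positive weight, so $\nu_\e$ is unique. For any forest $F$, both weights are at most $e^{-(V(F)-6n\eta)/\e}$. If $9n\eta$ is less than all positive values of $V(F)-V_{k(F)}$, Lemma \ref{l:ana} gives $\sup_t\|e^{tQ_\e}-e^{tQ/T}\|\le\kappa$. With Lemma \ref{l:duh}, this proves \eqref{red} for all $t\ge T$.

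Now let the orbit of $x$ converge to the hyperbolic equilibrium $\cM_i$. Then $\mathfrak a_x^\e\to\delta_i$, and $T\|Q_\e\|\to0$. So it suffices to show that $P_t(x,\cdot)$ is within $o(1)$ of $\pi_i$ for $\varrho_\e\le t\le T$. In a suitable Euclidean norm the flow is strictly contracting on a ball around $\cM_i$. Drive two copies, started at $x$ and at $y\in\cE_i$, by the same Brownian motion. By (F4), with probability $1-o(1)$ they are within distance $\e$ at a time $C\log(1/\e)$. By (F3), applied to a Lipschitz modification of $b$, and by monotonicity in time, $\dtv(P_t(x,\cdot),P_t(y,\cdot))=o(1)$ for $t\ge\varrho_\e$, uniformly in $y$. Average over $y\sim\pi_i$ and use Lemma \ref{l:reg}(2).
\end{proof}

\section{Mixing time}\label{s:mix}

\begin{proof}[Proof of Theorem \ref{t:mix}]
Letting $t\to\infty$ in \eqref{red} shows that $\mu_\e$ is within $\kappa$ of $\sum_j\nu_\e(j)\mu_\e^{\cE_j}$. The valleys are disjoint, so the lift $m\mapsto\sum_jm(j)\mu_\e^{\cE_j}$ is an isometry for total variation. This proves \eqref{prof}. Put
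\[
D_\e(t)=\sup_{x\in\cK}\dtv(x_\e(t;x),\mu_\e),\qquad d_\e(t)=\max_i\dtv(y_\e(t;i),\nu_\e).
\]
Both functions are nonincreasing. By convexity, and since $\mathfrak a^\e_{z_i}=\delta_i$,
\begin{equation}\label{Dd}
|D_\e(t)-d_\e(t)|\le\kappa\qquad(t\ge e^{\eta/\e}).
\end{equation}

Let $\delta<1/2$ and $t_\e=\mathfrak T_\e(\delta)$. Since $d_\e(0)\ge1/2$, we have $d_\e(t_\e)=\delta$ and $t_\e\ge c/\|Q_\e\|\ge e^{r_0/\e}$. Along any sequence $\e\to0$, extract a subsequence on which $e^{st_\e Q_\e}$ and $\nu_\e$ converge. Then $d_\e(st_\e)\to d(s)$, with $d(1)=\delta$ and $d(k)\le(2\delta)^k\to0$. By Lemma \ref{l:strict}, $d(s)>\delta$ for $s<1$ and $d(s)<\delta$ for $s>1$. By \eqref{Dd}, $T_\e^{\rm mix}(\delta)/t_\e\to1$ along the subsequence. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:exp}]
Let $\bar Q_\e$ be the generator with rates $\bar r_\e$. By Theorem \ref{t:EK}, $r_\e(F)/\bar r_\e(F)\to1$ for optimal forests. The other forests are negligible for both families of rates, as in the proof of Theorem \ref{t:red}. Lemma \ref{l:ana} gives $\sup_t\|e^{tQ_\e}-e^{t\bar Q_\e}\|\to0$, and (1) follows.

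Let $\lambda_1,\dots,\lambda_{n-1}$ be the nonzero eigenvalues of $-\bar Q_\e$, and put $c_k=\sum_{k(F)=k}\bar r_\e(F)$. By \eqref{forest}, $c_k/c_1$ is the elementary symmetric polynomial of degree $k-1$ in the numbers $1/\lambda_l$. By \eqref{sector}, $\theta_\e=\sum_l1/\lambda_l$ is comparable to $\sum_l1/|\lambda_l|$. Hence $c_k/c_1\le(C\theta_\e)^{k-1}$ and $\theta_\e\ge e^{r_0/\e}$. The ratios that define $\varpi(F)$ are thus bounded. Each is zero or has the form $(1+o(1))C\e^{l/2}e^{a/\e}$, so it converges.

By \eqref{forest}, $z(z-\theta_\e\bar Q_\e)^{-1}$ converges to the right-hand side of \eqref{lap}. So all subsequential limits of $e^{t\theta_\e\bar Q_\e}$ coincide, which proves (2). The invariant distribution of $\bar Q_\e$ converges to $\nu$, again by \eqref{forest}.

By \eqref{res}, the rational function \eqref{lap} is bounded on $\mathbb S$, so its poles have negative real part. Its value at $z=0$ is $\nu(j)$. Hence $d(t)\to0$ as $t\to\infty$. Lemma \ref{l:strict} and \eqref{Dd} now give the limit in (3). Finally, the trace of \eqref{lap} exceeds one, because $\varpi$ charges forests with two roots. So $d\not\equiv0$, and $d(t)\le(2d(t/k))^k$ forces $d(0+)\ge1/2$.
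\end{proof}

\section{Proof of Proposition \ref{p:geo}}\label{s:geo}

From now on $b$ is smooth. The Hamiltonian of the action is $H(x,p)=|p|^2+b(x)\cdot p$. Suppose that a curve minimizes the action among all paths, of any duration, with the same endpoints. It is classical that it is smooth, and that with $p=(\dot\gamma-b)/2$ it solves
\begin{equation}\label{ham}
\dot\gamma=b(\gamma)+2p,\qquad\dot p=-Db(\gamma)^{T}p,\qquad H(\gamma,p)=0 .
\end{equation}
Its action is $\int|p|^2$. The equation for $p$ is linear. So $p$ vanishes either everywhere or nowhere, and on bounded curves
\begin{equation}\label{psmall}
|p(t)|^2\le C\int_{t-1}^t|p|^2 .
\end{equation}
Connections are minimizing on every bounded interval.

\subsection{Connections}
A curve is \emph{calibrated} by $v_L=V(L,\cdot)$ if its action on every interval equals the increment of $v_L$. Such a curve is minimizing. At a point where $v_L$ is differentiable we have $H(x,\nabla v_L)\le0$. By the equality case of Fenchel's inequality, a calibrated curve that ends at such a point has $p=\nabla v_L$ there.

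\begin{lemma}\label{l:conn}
Let $L\ne L'$ be classes.
\begin{enumerate}
\item Every $x$ is the endpoint of a bounded curve on $(-\infty,0]$ calibrated by $v_L$.
\item Suppose that $x$ lies in no class and that $V(L,x)+V(x,L')=V(L,L')$. Then $x$ lies on a connection from a class $L^-$ to a class $L^+\neq L^-$, and
\[
V(L,L^-)+V(L^-,L^+)+V(L^+,L')=V(L,L').
\]
\item If $(L,L')$ is the only optimal route from $L$ to $L'$, there is a connection from $L$ to $L'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take nearly optimal paths to $x$ from an $\omega$-limit set in $L$, and extend them to $(-\infty,0]$ by an orbit in that set. They are uniformly bounded and equicontinuous. By lower semicontinuity, any locally uniform limit is calibrated.

(2) In the same way, there is a curve on $[0,\infty)$ from $x$ whose action equals the decrease of $V(\cdot,L')$. The concatenation $\gamma$ satisfies
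\[
V(L,\gamma(s))+I(\gamma|_{[s,t]})+V(\gamma(t),L')=V(L,L')\qquad(s\le0\le t).
\]
Its action is finite. So its limit set at $+\infty$ is invariant under the flow, and any two points of this set are equivalent. Hence this set lies in a class $L^+$. Similarly, the limit set at $-\infty$ lies in a class $L^-$. Letting $s\to-\infty$ and $t\to\infty$ gives $I(\gamma)=V(L^-,L^+)$ and the stated identity. If $L^-=L^+$, then $I(\gamma)=0$ and $x\in L^-$, which is excluded.

(3) Nearly optimal paths from $L$ to $L'$ cross the boundary of a small neighborhood of $L$. A limit of the crossing points satisfies the hypotheses of (2), and necessarily $L^-=L$ and $L^+=L'$.
\end{proof}

Fix a regular pair $(i,j)$. Put
\[
D=V(i,j),\qquad v=v_i,\qquad\bar v=V(\cdot,\cM_j),\qquad\cO=\{v+\bar v=D\}.
\]
We have $v+\bar v\ge D$ everywhere, and $\cO$ is compact.

A connection that ends in $\cM_j$ has zero action once it is in $\cE_j$. So $p\equiv0$ on it, and it is an orbit of the flow. In particular, it cannot start from $\cM_i$. By Lemma \ref{l:conn}(3), the pair therefore has a gate. Likewise, each of its gates $\Gamma$ is the end of an instanton and the origin of an orbit to $\cM_j$. Hence $v=D$ and $\bar v=0$ on $\Gamma$. By Lemma \ref{l:conn}(2) and regularity,
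\begin{equation}\label{O}
\cO=\cM_i\cup\{\text{instantons}\}\cup\{\text{gates}\}\cup\{\text{orbits from a gate to }\cM_j\}\cup\cM_j .
\end{equation}
The function $v$ is less than $D$ on the first two sets, and equal to $D$ on the last three.

\subsection{Local invariant manifolds}

\begin{lemma}\label{l:man}
Let $\Gamma$ be a hyperbolic equilibrium or periodic orbit of $b$. Near $\Gamma$, the local stable manifold of $\Gamma\times\{0\}$ for \eqref{ham} is the graph of $-\nabla W^+$, for a smooth function $W^+$. Both $W^+$ and $\nabla W^+$ vanish on the local stable manifold of $\Gamma$ for $b$. On $\Gamma$, the Hessian of $W^+$ is nonnegative, and its kernel is the tangent space of that manifold. The same statements hold for the unstable manifolds, with the graph of $+\nabla W^-$.
\end{lemma}

\begin{proof}
The linearization along $\Gamma\times\{0\}$ is $\dot X=Db\,X+2\Pi$, $\dot\Pi=-Db^T\Pi$. Its exponents are those of $\Gamma$ and their negatives. So an equilibrium lifts to a hyperbolic equilibrium. Along a periodic orbit, $\partial_pH=b\ne0$, and the lifted orbit is hyperbolic within $\{H=0\}$. In both cases the stable manifold is a smooth Lagrangian manifold contained in $\{H=0\}$.

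Its tangent vectors along $\Gamma\times\{0\}$ generate solutions with $X$ bounded and $\Pi$ exponentially decaying. Since $\frac d{dt}(X\cdot\Pi)=2|\Pi|^2$,
\[
-X(0)\cdot\Pi(0)=2\int_0^\infty|\Pi|^2dt .
\]
Thus $X(0)=0$ forces $\Pi=0$, and the manifold is locally the graph of a closed one-form. This form vanishes on $\Gamma$, so it is exact. The identity also gives the sign of the Hessian. It shows that the kernel consists of the initial values of the solutions of $\dot X=Db\,X$ that are bounded for $t\ge0$. Finally, the manifold contains the stable manifold of $\Gamma$ for $b$, lifted to $p=0$. The unstable case follows by reversing time.
\end{proof}

\subsection{Proof of part (1)}
A calibrated curve that ends at a point $y$ near $\cM_i$ stays in $\{v\le v(y)\}$, and its momentum is small by \eqref{psmall}. It therefore lies in the local unstable manifold of $\cM_i\times\{0\}$. So $\nabla v=\nabla W^-$ almost everywhere near $\cM_i$, and $v=W^-$ there. In particular, near $\cM_i$ the function $v$ is smooth, and $v$ and $|\nabla v|^2$ are comparable to the squared distance to $\cM_i$.

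Let $\gamma$ be an instanton and $x=\gamma(t_0)$. Choose $s<t_0$ with $\gamma(s)$ in the neighborhood just considered. Let $\Xi(y)$ be the position, after a time $t_0-s$, of the solution of \eqref{ham} that starts at $(y,\nabla v(y))$. We claim that $D\Xi(\gamma(s))$ is invertible. Indeed, $\gamma$ minimizes $v(\phi(s))+I(\phi)$ among the paths on $[s,t_0+1]$ that end at $\gamma(t_0+1)$. So the second variation is nonnegative. A vector in the kernel of $D\Xi$ generates a Jacobi field that vanishes at $t_0$. Extended by zero, this field makes the second variation vanish. It thus minimizes the second variation and solves the Jacobi equation on all of $[s,t_0+1]$. Hence it is zero, which proves the claim.

Any calibrated curve that ends at $x$ can be continued by $\gamma$ to a calibrated curve. The continued curve is smooth, so it coincides with $\gamma$. By compactness, every calibrated curve that ends at a point $x'$ near $x$ is close to $\gamma$ on $[s,t_0]$, after a time shift. So at time $s$ it is at $\Xi^{-1}(x')$, with momentum $\nabla v(\Xi^{-1}(x'))$. Its final momentum is therefore a smooth function of $x'$, and this function equals $\nabla v(x')$ almost everywhere. Hence $v$ is smooth near $x$, and $\dot\gamma=(b+2\nabla v)(\gamma)$.

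Consider $\tilde b=-(b+2\nabla v)$ on the open set where $v$ is smooth, with the sets $\cM_l$, $l\ne i$, removed. Near $\cM_i$ its flow $\tilde\psi_t$ is the reversed Hamiltonian flow on the unstable manifold. So $\cM_i$ is a hyperbolic attractor of $\tilde b$, with the same exponents as for $b$. Let $\Omega$ be its basin. It contains all instantons, and on it
\begin{equation}\label{HJ}
H(x,\nabla v)=0,\qquad\tilde b\cdot\nabla v=-|\nabla v|^2 .
\end{equation}

By Liouville's formula, $\dv b$ and $\dv\tilde b$ have the same time average on $\cM_i$. So $f=\dv b+\Delta v=\frac12(\dv b-\dv\tilde b)$ has average zero there. The equation in \eqref{transp} reads $\tilde b\cdot\nabla\log A=f$, and it thus has a solution $k_0$ on $\cM_i$. Let $\vartheta:\Omega\to\cM_i$ be the asymptotic phase, which is constant if $\iota_i=0$. It is a standard consequence of hyperbolicity that $\vartheta$ is smooth, and that $\tilde\psi_t-\tilde\psi_t\circ\vartheta$ decays exponentially with all its derivatives, locally uniformly. Therefore
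\[
\log A(x)=k_0(\vartheta x)-\int_0^\infty\big[f(\tilde\psi_tx)-f(\tilde\psi_t\vartheta x)\big]dt
\]
is a smooth solution. The ratio of two solutions is constant along orbits, and hence constant. The normalization fixes $A$.\qed

\subsection{Proof of parts (2) and (3)}
Let $\Gamma$ be a gate of the pair, and let $W=W^+$. The local stable manifold of $\Gamma$ is a two-sided hypersurface. By Lemma \ref{l:man} and Taylor's formula, $W=\zeta^2/2$, where $\zeta$ is a smooth defining function of this hypersurface. The equation $H(x,-\nabla W)=0$ is \eqref{eik}.

The flow $\psi_t$ of $b-2\nabla W$ is the Hamiltonian flow on the stable manifold, so it attracts a neighborhood of $\Gamma$. We take $\cN_\Gamma$ small, open and forward invariant under $\psi_t$. We also take the closures $\overline{\cN_\Gamma}$ to be disjoint from one another and from the stable classes. Along $\psi_t$,
\begin{equation}\label{zdot}
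\dot\zeta=-\zeta|\nabla\zeta|^2,\qquad\dot W=-|\nabla W|^2 .
\end{equation}
So the integral defining $A_\Gamma$ converges. Also, the path $t\mapsto\psi_tx$ has action $W(x)$, whence
\begin{equation}\label{vW}
v+W\ge v+\bar v\ge D\qquad\text{on }\overline{\cN_\Gamma}.
\end{equation}

Let $\mathcal B$ be the basin of $\cM_j$. It is open, since it consists of the points whose orbit enters the interior of $\cE_j$. The unstable manifold of $\Gamma$ for $b$, with $\Gamma$ removed, has two connected branches. A point of a branch at which $\bar v=0$ lies in $\cO$ and has $v=D$. By \eqref{O}, it lies in $\mathcal B$. So the intersection of $\mathcal B$ with a branch is both open and closed in the branch. Hence one branch is contained in $\mathcal B$, and we choose the sign of $\zeta$ so that $\zeta>0$ on it near $\Gamma$.

By \eqref{eik}, an orbit of $b$ that starts close to $\Gamma$ with $\zeta>0$ leaves a fixed neighborhood of $\Gamma$, and it does so close to this branch. So, if $\cN_\Gamma$ is small, $\overline{\cN_\Gamma}\cap\{\zeta>0\}\subset\mathcal B$, and
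\begin{equation}\label{plus}
\bar v=0\quad\text{and}\quad v\ge D\qquad\text{on }\overline{\cN_\Gamma}\cap\{\zeta\ge0\}.
\end{equation}
An instanton has $v<D$, so it arrives through $\{\zeta<0\}$. The other branch is therefore disjoint from $\mathcal B$, since otherwise $v\ge D$ would hold on both sides. Put $\cO^+=\{v=D,\ \bar v=0\}$. By \eqref{O}, this compact set consists of $\cM_j$, the gates and their positive branches. These branches converge to $\cM_j$. So, for $\cN_\Gamma$ small,
\begin{equation}\label{Oplus}
\cO^+\cap\overline{\cN_\Gamma}\cap\{\zeta\le0\}=\Gamma .
\end{equation}
This proves (2).

By \eqref{psmall}, an instanton $\gamma$ to $\Gamma$ has $p\to0$, so it lies in the stable manifold of $\Gamma\times\{0\}$. After its last entrance into $\overline{\cN_\Gamma}$ it therefore follows $\psi_t$, and $v+W=D$ along it. Conversely, let $x\in\overline{\cN_\Gamma}$ satisfy $\zeta(x)<0$ and $(v+W)(x)=D$. By \eqref{vW} and \eqref{O}, $x$ lies on an instanton. Continuing this instanton from $x$ by $\psi_tx$ gives a calibrated curve, which is smooth. So the instanton follows $\psi_tx$, stays in $\overline{\cN_\Gamma}$, and ends at $\Gamma$.

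By \eqref{plus} and \eqref{Oplus}, the compact sets
\[
\mathcal P_\rho=\overline{\cN_\Gamma}\cap\{\zeta=-\rho\}\cap\{v+W=D\}
\]
accumulate only on $\Gamma$ as $\rho\to0$. So all instantons make their last entrance with $\zeta\le-\rho_0$, for some $\rho_0>0$. After that, $\zeta$ increases strictly to zero by \eqref{zdot}. This proves (3), and the set of crossing points is $\mathcal P_\rho$.\qed

\begin{lemma}\label{l:indep}
The nondegeneracy of an instanton $\gamma$ and the number $\omega(\gamma)$ do not depend on $\rho$.
\end{lemma}

\begin{proof}
Near the part of $\gamma$ in $\cN_\Gamma$, put $X=b+\nabla v-\nabla W$. The two Hamilton--Jacobi equations give $X\cdot\nabla(v+W)=0$, and $X=\dot\gamma$ on $\gamma$. The Poincar\'e map of $X$ between two level sets of $\zeta$ thus preserves $v+W$. So it preserves nondegeneracy, and it divides the square root of the Hessian determinant by its Jacobian.

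On $\gamma$, the normal component of $X$ is $|\zeta||\nabla\zeta|$. By Liouville's formula, the Jacobian is $\exp\int\dv X$ times the ratio of the initial to the final normal component. Along $\gamma$, by \eqref{transp} and \eqref{zdot},
\[
\frac d{dt}\log\frac{AA_\Gamma}{|\zeta|}=-(\dv b+\Delta v)+\zeta\Delta\zeta+|\nabla\zeta|^2=-\dv X .
\]
These factors cancel in \eqref{omega}.
\end{proof}

\section{Proof of Theorem \ref{t:EK}}\label{s:EK}

We keep the notation of Sections \ref{s:red} and \ref{s:geo}. The rate $r_\e(i,j)$ does not depend on $\eta$, and we choose $\eta$ after the geometric objects. By Lemma \ref{l:rates}, it suffices to evaluate $q(i,j)/T$.

\subsection{The occupation density of one cycle}
Consider the measure
\[
\frac1T\,\EE_{\pi_i}\int_0^S\mathbf 1\{x_\e(t)\in\cdot\,\}\,dt=\frac1T\sum_{k\ge0}\int_0^T\pi_iR^kP_s\,ds .
\]
Its mass is $1+O(\kappa)$. Applied to $\cL\phi$, with $\phi\in C_c^\infty$, it gives $T^{-1}\sum_k\pi_iR^k(P\phi-\phi)=T^{-1}\sum_lQ(i,l)\pi_l(\phi)$. So it has a smooth density $g\ge0$, and
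\begin{equation}\label{poisson}
\cL^*g=\frac1T\sum_lQ(i,l)\,\pi_l .
\end{equation}
By \eqref{one}, $\int_{B(y,\e)}g\le Ce^{-(v(y)-5\eta)/\e}$. On the support of $\pi_l$ we have $v\le V(i,l)+3\eta$. Hence (F2), Lemma \ref{l:reg}(4) and \eqref{qb} give
\begin{equation}\label{gup}
g\le e^{-(v-9\eta)/\e}\qquad\text{uniformly on compact sets}.
\end{equation}

\begin{proposition}\label{p:wkb}
Let $\cC\subset\Omega$ be compact. If $\eta$ is small enough, then, uniformly on $\cC$,
\[
g=(1+o(1))\,(2\pi\e)^{-(d-\iota_i)/2}A\,e^{-v/\e}.
\]
\end{proposition}

\begin{proof}
Let $B\subset\Omega$ be a small sublevel set of $v$. We may assume that $B\subset\cC$. Let $\cC'\subset\Omega$ be a compact neighborhood of the closure of the forward $\tilde b$-orbit of $\cC$. For small $\eta$ it is disjoint from $\cE_l^{3\eta}$ for all $l\ne i$. Write $g=(2\pi\e)^{-(d-\iota_i)/2}Ae^{-v/\e}u$. By \eqref{HJ}, \eqref{transp} and \eqref{poisson}, on $\cC'$,
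\[
\tilde\cL u+\e\frac{\Delta A}Au=O(\kappa),\qquad\tilde\cL:=\e\Delta+(\tilde b+2\e\nabla\log A)\cdot\nabla .
\]
Here we used that $|Q(i,i)|\le Ce^{-(2r_0-5\eta)/\e}$ and that $v\le3\eta$ on $\supp\pi_i$. Also $0\le u\le e^{10\eta/\e}$ on $\cC'$, by \eqref{gup}.

Let $Y$ be the diffusion generated by $\tilde\cL$, with the drift modified outside $\cC'$ so as to be Lipschitz. Let $t_1,c_1$ be given by (F4). They do not depend on $\eta$, and we take $10\eta<c_1$. Put $t_\e=\e^{-1/2}$ and $M=\sup_Bu$. Let $\bar u$ equal $u$ on $B$ and $\inf_Bu$ elsewhere. Apply the Feynman--Kac formula, stopped on leaving $\cC'$. The potential contributes a factor $1+O(\e t_\e)$. So, for every stopping time $\sigma\in[t_\e,2t_\e]$,
\begin{equation}\label{FK}
u(x)=\EE_x[\bar u(Y_\sigma)]+o(1+M)\qquad\text{uniformly in }x\in\cC .
\end{equation}

On $B$ we have $\tilde\cL v\le-cv+C\e$. So, with probability at least $1/2$, $Y_{t_\e}$ is within $C\sqrt\e$ of a point $y_0\in\cM_i$, which we choose measurably. Choose a bounded $s\geq0$ with $\tilde\psi_sy_0=z_i$, and put $\sigma=t_\e+s+1$. On the complementary event put $\sigma=t_\e$. By Gronwall's lemma, with probability at least $1/4$ the first event occurs and $Y_{\sigma-1}$ is within $C'\sqrt\e$ of $z_i$. By (F3), the laws of $Y_\sigma$ for any two starting points in $\cC$ are therefore at distance at most $1-c_2$, where $c_2>0$ does not depend on $\e$.

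Now \eqref{FK} gives $\operatorname{osc}_\cC u\le(1-c_2)\operatorname{osc}_Bu+o(1+M)$. Hence $u=M+o(1+M)$ on $\cC$. For small $\eta$, \eqref{one} gives $\int_Bg\to1$. By Laplace's method and the normalization in \eqref{transp}, $\int_B(2\pi\e)^{-(d-\iota_i)/2}Ae^{-v/\e}\to1$. So $M\to1$.
\end{proof}

\subsection{Test functions}
We first fix a cutoff. By \eqref{Oplus}, there is $\chi\in C_c^\infty$, with $0\le\chi\le1$, that equals one near $\cO^+$ and satisfies
\[
\supp\chi\subset\mathcal B\cup\bigcup_\Gamma\cN_\Gamma,\qquad\zeta>0\ \text{ on }\supp\chi\cap\partial\cN_\Gamma .
\]
Consider the compact sets
\[
Z_\rho=\supp\nabla\chi\setminus\bigcup_\Gamma\big(\cN_\Gamma\cap\{\zeta<-2\rho\}\big).
\]
They decrease as $\rho\downarrow0$. On their intersection $\bar v=0$, by \eqref{plus}, and this intersection is disjoint from $\cO^+$. So $v>D$ on it. We can therefore fix $\rho$ so small that
\begin{equation}\label{rho}
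\min_{Z_\rho}v>D,\qquad\zeta>2\rho\ \text{ on }\supp\chi\cap\partial\cN_\Gamma,\qquad\chi=1\ \text{ near }\mathcal P_\rho\subset\cN_\Gamma .
\end{equation}

Next we correct the phase. Let $a\ne0$ be small. For $t>0$, define on $\overline{\cN_\Gamma}$ the smooth function
\[
\zeta_1(x)=\int_0^t\exp\Big\{-\int_0^s|\nabla\zeta|^2(\psi_ux)\,du\Big\}\,\Delta\zeta(\psi_sx)\,ds .
\]
It satisfies
\[
(b-2\nabla W)\cdot\nabla\zeta_1-|\nabla\zeta|^2\zeta_1+\Delta\zeta=\exp\Big\{-\int_0^t|\nabla\zeta|^2(\psi_ux)\,du\Big\}\Delta\zeta(\psi_tx).
\]
Choose $t\ge1/|a|$ so large that the right-hand side is smaller in modulus than $\frac12|a||\nabla\zeta|^2$. By \eqref{zdot}, $\zeta\zeta_1=\int_0^t(\zeta\Delta\zeta)(\psi_sx)\,ds$. So $e^{-\zeta(\zeta_1+a)}\to A_\Gamma$ uniformly as $a\to0$.

Put $\xi=\zeta+\e(\zeta_1+a)$. By \eqref{eik},
\[
\begin{split}
B_\e&:=b\cdot\nabla\xi+\e\Delta\xi-\xi|\nabla\xi|^2\\
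&\phantom{:}=\e\big[(b-2\nabla W)\cdot\nabla\zeta_1-|\nabla\zeta|^2\zeta_1+\Delta\zeta-a|\nabla\zeta|^2\big]+O(\e^2).
\end{split}
\]
Thus $B_\e$ \emph{has the sign of $-a$} on all of $\cN_\Gamma$.

Let $G(s)=N_\e^{-1}\int_{-\infty}^s\mathbf 1\{|u|\le\rho\}e^{-u^2/2\e}du$, where $N_\e\sim\sqrt{2\pi\e}$ is chosen so that $G(\rho)=1$. Let $\tilde\phi=G(\xi)$ on each $\cN_\Gamma$ and $\tilde\phi=1$ elsewhere, and put $\phi=\chi\tilde\phi$. By \eqref{rho}, $\phi$ is Lipschitz and compactly supported. In $\cN_\Gamma$, in the sense of distributions,
\begin{equation}\label{Lphi}
\cL\tilde\phi=N_\e^{-1}e^{-\xi^2/2\e}\Big[B_\e\mathbf 1\{|\xi|<\rho\}\,dx+\e|\nabla\xi|\,\big(dS_{\{\xi=-\rho\}}-dS_{\{\xi=\rho\}}\big)\Big].
\end{equation}

\subsection{Evaluation of the flux}
The function $\phi$ equals one near $\cM_j$ and vanishes near the other stable classes. So, for small $\eta$, \eqref{poisson} gives
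\[
q(i,j)/T=\int\phi\,\cL^*g=\langle\cL\phi,g\rangle .
\]
Call a term \emph{negligible} if it is $O(e^{-(D+c)/\e})$ for some $c>0$. The difference $\cL\phi-\chi\cL\tilde\phi$ is a function supported in $Z_\rho$, and it is bounded by a power of $1/\e$. By \eqref{rho} and \eqref{gup}, its contribution is negligible if $\eta$ is small. The contribution of $\{\xi=\rho\}$ is negligible too, because $v\ge D$ there by \eqref{plus}. The volume term in \eqref{Lphi} has the sign of $-a$, and $\chi g\ge0$. Consequently, up to negligible terms, $q(i,j)/T$ is at most
\begin{equation}\label{flux}
\frac\e{N_\e}\sum_\Gamma\int_{\{\xi=-\rho\}}\chi\,g\,e^{-\xi^2/2\e}\,|\nabla\xi|\,dS
\end{equation}
if $a>0$, and at least \eqref{flux} if $a<0$.

On $\cN_\Gamma$ we have $e^{-\xi^2/2\e}=(1+O(\e))e^{-W/\e}e^{-\zeta(\zeta_1+a)}$. Let $\cC\subset\Omega\cap\{\chi=1\}$ be a small compact neighborhood of the crossing points. On the part of $\{\xi=-\rho\}$ outside $\cC$ we have $v+W\ge D+c$, where $c>0$ does not depend on $\eta$ or $a$. By \eqref{gup}, this part is negligible for small $\eta$. Inside $\cC$ we apply Proposition \ref{p:wkb}.

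It remains to move the surface. The surface $\{\xi=-\rho\}$ is the image of $\Sigma_\Gamma$ under a map $y\mapsto y_\e$ that is $O(\e)$-close to the identity in $C^1$. In $\cC$,
\[
(v+W)(y_\e)=(v+W)(y)+O(\e)\,|\nabla(v+W)(y)|+O(\e^2).
\]
The measure $e^{-(v+W)/\e}dS$ on $\Sigma_\Gamma\cap\cC$ has mass $e^{-(D+o(1))/\e}$, and it concentrates on $\mathcal P_\rho$. There $\nabla(v+W)=0$, by \eqref{vW}. Hence \eqref{flux} equals
\[
(1+o(1))\sqrt{\frac\e{2\pi}}\,(2\pi\e)^{-(d-\iota_i)/2}\sum_\Gamma\int_{\Sigma'_\Gamma}A\,e^{-\zeta(\zeta_1+a)}\,|\nabla\zeta|\,e^{-(v+\rho^2/2)/\e}\,dS,
\]
and it dominates the negligible terms. Let $\e\to0$ and then $a\to0$ from each side. This proves \eqref{EKint}.

If all instantons are nondegenerate, the compact sets $\mathcal P_\rho$ are discrete, and hence finite. Laplace's method on the hypersurfaces $\Sigma_\Gamma$ then gives \eqref{EK}.\qed

\section{Proof of Theorem \ref{t:BR}}\label{s:BR}

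\subsection{Critical points}
By \eqref{orth}, for a path from $x$ to $y$,
\begin{equation}\label{act}
\begin{split}
I(\phi)&=U(y)-U(x)+\frac14\int|\dot\phi+b^\dagger|^2\\
&=\frac{U(y)-U(x)}2+\frac14\int\big(|\dot\phi+\ell|^2+|\nabla U|^2\big).
\end{split}
\end{equation}
The first form gives $V(x,y)\ge\Theta(x,y)-U(x)$. Hence the local minima are stable. The second form shows that a loop through two distinct points has action bounded below, because it must cross a shell on which $\nabla U\ne0$. Since $U$ is a strict Lyapunov function, the classes are exactly the critical points.

Let $c$ be a critical point, and put $\mathbb H=\nabla^2U(c)$ and $\mathbb A=Db(c)$. Expanding $b\cdot\nabla U=-|\nabla U|^2$ at $c$ gives $b(c)=0$ and
\begin{equation}\label{lyapeq}
\mathbb A^T\mathbb H+\mathbb H\mathbb A=-2\mathbb H^2 .
\end{equation}
By the inertia theorem \cite{OS}, $c$ is hyperbolic, and its unstable dimension is the index of $\mathbb H$. So only the minima are stable, and the saddles are gates. Multiplying \eqref{lyapeq} by $\mathbb H^{-1}$ and taking the trace gives $\dv\ell(c)=0$. So the integrals in \eqref{BR} converge.

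At a saddle $\sigma$, \eqref{lyapeq} shows that $\mathbb H$ is negative on the unstable eigenvector. The two separatrices therefore enter the two different local components of $\{U<U(\sigma)\}$. The same holds for $b^\dagger$.

\subsection{Optimal forests}
Fix a nonempty set $\mathscr R\subset\sV$ of roots. For forests with these roots, $\sum_{(i,j)\in F}U(m_i)$ is constant, and $V(i,j)+U(m_i)\ge\Theta(m_i,m_j)$ on each edge. We construct a forest that minimizes $\sum\Theta(m_i,m_j)$ and has equality on every edge.

Start with $\mathscr A=\mathscr R$. While $\mathscr A\ne\sV$, let $h$ be the least value of $\Theta$ between a minimum in $\mathscr A$ and a minimum outside $\mathscr A$. The minima in any one component of $\{U<h\}$ are either all in $\mathscr A$ or all outside it. By Morse theory, some saddle $\sigma$ of height $h$ joins a component $C$ of the second kind to a component $C'$ of the first kind. Let $m_i\in C$ be the end of its $b^\dagger$-separatrix in $C$, and let $m_j\in C'$ be the end of its $b$-separatrix in $C'$. Follow the first separatrix backward and the second forward. By \eqref{act}, this gives $V(i,j)+U(m_i)=h=\Theta(m_i,m_j)$. Add the edge $(i,j)$ to the forest, and add $i$ to $\mathscr A$.

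This is Prim's algorithm for the symmetric weights $\Theta$, with $\mathscr R$ merged into one vertex. So the resulting forest minimizes $\sum\Theta$. It follows that every forest of least cost with roots $\mathscr R$ satisfies
\begin{equation}\label{VT}
V(i,j)=\Theta(m_i,m_j)-U(m_i)
\end{equation}
on each edge. By Lemma \ref{l:direct}, its edges are also direct. This covers all the pairs in the theorem.

\subsection{Regularity and the prefactor}
Let $(i,j)$ be such a pair, and put $h=\Theta(m_i,m_j)$. Refine a given optimal route to a maximal one. By Lemma \ref{l:conn}(3), its consecutive members are joined by connections. Together these form a path from $m_i$ to $m_j$ with action $h-U(m_i)$. Let $y$ be a point where $U$ is maximal on this path, so that $U(y)\ge h$. By \eqref{act}, $U(y)=h$, the connections solve $\dot\phi=-b^\dagger$ before $y$, and they solve $\dot\phi=b$ after $y$. In particular, $U<h$ on the rest of the path.

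Connections are smooth and, by \eqref{ham}, do not pass through equilibria. Also $b\ne-b^\dagger$ away from the critical points. So $y$ is a critical point on the route, and it is not a minimum. If its index were at least two, then $\{U<h\}$ would be locally connected at $y$, and we would get $\Theta(m_i,m_j)<h$. Thus $y$ is a saddle.

The two connections adjacent to $y$ are a reversed $b^\dagger$-separatrix and a $b$-separatrix. By hypothesis, their other ends are minima. Since the pair is direct, these minima are $m_i$ and $m_j$. So the route is $(m_i,y,m_j)$, and the pair is regular. Conversely, each saddle in the sum \eqref{BR} is a gate of the pair, by \eqref{act} and \eqref{VT}. Only one of its $b^\dagger$-separatrices ends at $m_i$, since otherwise $m_i$ and $m_j$ would lie in the same component of $\{U<h\}$. The instantons are therefore the reversed curves $\gamma_\sigma$.

By \eqref{act}, $v=U-U(m_i)$ on the $b^\dagger$-basin of $m_i$, which is an open set containing the instantons. There $\dv b+\Delta v=-\dv\ell$. So, along an instanton $\gamma$,
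\[
A(\gamma(t))=\sqrt{\det\nabla^2U(m_i)}\ \exp\int_{-\infty}^t(\dv\ell)(\gamma(s))\,ds .
\]
By Lemma \ref{l:indep}, we may let $\rho\to0$ in \eqref{omega}. Then $A_\Gamma\to1$. Differentiating \eqref{eik} at $\sigma$ gives $\nabla\zeta(\sigma)=\sqrt{\lambda_\sigma}\,e$, where $e$ is a unit vector with $\mathbb A^Te=\lambda_\sigma e$.

At the crossing point $\nabla(v+W)=0$. So the Hessian of $v|_{\Sigma_\Gamma}$ is the restriction of $\nabla^2(U+W)$ to the tangent space, and it converges to $\mathbb H|_{e^\perp}$. By \eqref{lyapeq}, $\mathbb H^{-1}\mathbb A^T+\mathbb A\mathbb H^{-1}=-2\,\mathrm{Id}$, whence $e\cdot\mathbb H^{-1}e=-1/\lambda_\sigma$. Since $\mathbb H$ has exactly one negative eigenvalue, $\mathbb H|_{e^\perp}$ is positive definite, and
\[
\det(\mathbb H|_{e^\perp})=(e\cdot\mathbb H^{-1}e)\det\mathbb H=-\det\mathbb H/\lambda_\sigma .
\]
So the instantons are nondegenerate, and \eqref{omega} becomes the summand in \eqref{BR}.\qed

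\end{document}
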